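# On finding minimal highly connected spanning subgraphs in parallel

Claude

*Autonomous unpublished manuscript*

## Abstract

A $\lambda$-connected (di)graph is *minimal* if removing any edge destroys its $\lambda$-connectivity. A minimal $\lambda$-connected spanning subgraph is easy to find by testing the edges one after another. NC algorithms have been known since the early 1990s for strong connectivity and for two-connectivity of undirected graphs. To our knowledge none was known for higher connectivity, even with randomization. We resolve this problem for every fixed $\lambda$, by means of a structural result that says roughly the following.

> *If any one or two edges of a set $I$ can be deleted without losing $\lambda$-connectivity, then a $\lambda^{-O(1)}$ fraction of $I$ can be deleted at once, and such a subset can be found quickly in parallel.*

We obtain a deterministic algorithm that, on an input with $m$ edges, finds a minimal $\lambda$-connected spanning subgraph in time $(\lambda\log m)^{O(1)}$ with $m^{O(1)}$ processors. It applies to graphs and digraphs, and to edge and vertex connectivity. For edge connectivity of undirected graphs we remove the dependence on $\lambda$, so that this problem is in NC even when $\lambda$ is part of the input.

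## 1 Introduction

Finding a smallest $\lambda$-connected spanning subgraph is NP-hard in general. Its local counterpart asks only for an inclusion-minimal one, and is a basic step in approximation algorithms for network design [6]. The obvious algorithm for it is highly sequential, since each deletion may make many other edges indispensable.

Gibbons, Karp, Ramachandran, Soroker and Tarjan [10] showed that a minimal strongly connected spanning subgraph can be found in NC. Kelsen and Ramachandran [16], and Han, Kelsen, Ramachandran and Tarjan [13], treated 2-edge-connectivity and biconnectivity. This paper answers the question that these results leave behind.

> Can a minimal $\lambda$-connected spanning subgraph be found in NC for $\lambda\ge3$ in graphs, and for $\lambda\ge2$ in digraphs?

Our starting point is an idea that Basavaraju, Misra, Ramanujan and Saurabh [1] developed for parameterized algorithms. Call $F\subseteq E(G)$ a *deletion set* if $G-F$ is $\lambda$-connected, and call an edge $e$ *deletable* if $\{e\}$ is a deletion set. They showed that an abundance of deletable edges forces a large deletion set, unless the graph has a cycle-like structure. For instance, for edge connectivity in digraphs, more than $\lambda k^2$ deletable edges force a deletion set of size $k$.

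We need a version of this principle that is linear, weighted and parallel. Call a set $I$ of edges *compatible* if every subset of at most $\mu$ edges of $I$ is a deletion set, where $\mu=1$ in digraphs and $\mu=2$ in undirected graphs. Put $\gamma=2$ for edge connectivity and $\gamma=6$ for vertex connectivity.

**Theorem 1.1.** *Let $G$ be a $\lambda$-connected (di)graph with $n$ vertices and $m$ edges. For vertex connectivity, assume $n\ge3\lambda$. Let $I$ be a compatible set with weights $w:I\to\{0,\dots,m\}$, and let $G-I$ be $(\lambda-r)$-connected, where $1\le r\le\lambda$. Then $I$ contains a deletion set $F$ with*
$$w(F)\ge \frac{w(I)}{(r+1)^{\gamma}}.$$
*It can be found deterministically in time $O(r\lambda\log^3m)$ with $m^{O(1)}$ processors.*

The choice $r=\lambda$ is always allowed. A long cycle with $\lambda=1$ shows that $\mu=1$ would not suffice in undirected graphs. We apply the theorem to the following problem, in which edges outside $W$ may not be removed.

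> **Minimal $\lambda$-Connected Subgraph**
>
> **Input:** A $\lambda$-connected (di)graph $G$ and a set $W\subseteq E(G)$.
>
> **Task:** Find an inclusion-maximal deletion set $F\subseteq W$.

**Theorem 1.2.** *In both graphs and digraphs, Minimal $\lambda$-Connected Subgraph can be solved deterministically with $m^{O(1)}$ processors, in time $O(\lambda^4\log^4m)$ for edge connectivity and $O(\lambda^8\log^4m)$ for vertex connectivity.*

The exponent in the processor bound does not depend on $\lambda$. Hence all four variants are in NC whenever $\lambda=\log^{O(1)}m$. In one variant we need no bound on $\lambda$.

**Theorem 1.3.** *For edge connectivity of undirected graphs, Minimal $\lambda$-Connected Subgraph is in NC with $\lambda$ part of the input.*

As an application, consider the algorithms of Cheriyan and Thurimella [6] for minimum-size $\lambda$-connected spanning subgraphs of simple (di)graphs. They compute a smallest edge set $M$ meeting lower bounds on the degrees, and then add any inclusion-minimal set of edges that yields $\lambda$-connectivity. The ratio is $1+1/\lambda$ for vertex connectivity and $1+2/(\lambda+1)$ for undirected edge connectivity. A parallel version was given in [6] for undirected graphs and $\lambda=2$.

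The first step reduces to maximum matching, which is in RNC [22]. The second is our problem with $W=E(G)\setminus M$. Thus the first ratio is attained in RNC for polylogarithmic $\lambda$, and the second for all $\lambda$. For digraphs the matching instance is bipartite, so [4] makes the algorithm deterministic.

**Related work.** The best earlier bound that we know for higher connectivity comes from the algorithm of Karp, Upfal and Wigderson [15] for general independence systems, which uses $O(\sqrt m)$ rounds of connectivity tests. Sparse certificates can be computed in parallel [5, 14], but they need not be minimal. The work [1] was continued in [2, 12], in the setting of sequential parameterized algorithms.

Removing a fixed fraction of the deletable edges in each round is the strategy of [10, 16]. Raising connectivity one unit at a time follows Goemans et al. [11], and replacing an edge by two opposite arcs follows Khuller and Vishkin [17]. Our covering routine is a parallel version of Frank's two-phase algorithm [9], in Nutov's extension to semi-intersecting families [23]. Its sequential guarantee, and its use for vertex connectivity, are due to Nutov. The parallelization uses halo families as in [8, 23], and generalizes Lovász's parallel computation of minimum-cost arborescences [18].

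**Organization of the paper.** Section 2 outlines the arguments, and Section 3 collects notation and facts about cuts. Section 4 gives the covering routine. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6. Section 7 lists open problems.

## 2 An overview of our results

Say that two deletable edges *conflict* if they do not form a deletion set together. In [1], one takes a maximal deletion set and charges every other deletable edge to the deletion that makes it undeletable. A maximal deletion set is precisely what we are trying to compute, so we charge to a maximal *conflict-free* set $I$ instead. Such a set is a maximal independent set in a graph, and can be found in NC.

We use the charges as weights. Deleting an edge of $I$ makes everything charged to it undeletable, so a heavy deletion set inside $I$ settles a large fraction of all deletable edges. This also disposes of the cycle-like obstruction of [1], because the edges running around such a cycle conflict with each other.

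To find a heavy deletion set, we remove all of $I$ and restore the connectivity one unit at a time. When $j$ units are missing, each minimum cut is crossed by at least $j+\mu$ removed edges. A constant number of covering steps repairs all these cuts, and each step leaves at least a $j/(j+\mu)$ fraction of the removed weight. The product of these fractions telescopes.

Each covering step grows many disjoint chains of nested minimum cuts simultaneously. Chains are also the main structure in [1]. Here a whole chain is obtained from one shortest-path computation, and $O(\log n)$ stages suffice.

When $\lambda$ is large, applying Theorem 1.1 with $r=\lambda$ loses too much. For undirected edge connectivity we therefore round a packing linear program first. This gives a compatible set that is nearly as large as an optimal deletion set and whose removal lowers the connectivity by only $O(\log^2m)$. Theorem 1.1 then loses only a polylogarithmic factor.

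## 3 Preliminaries

**Graphs and digraphs.** We assume $n\ge2$ and $\lambda\ge1$. A (di)graph is *$\lambda$-connected* if every ordered pair of distinct vertices is joined by $\lambda$ paths that are edge-disjoint (edge connectivity) or internally vertex-disjoint (vertex connectivity). In the first case parallel edges are allowed and are listed individually. In the second the input is simple.

Replacing each edge of a graph by two opposite arcs preserves its connectivity, and we make this identification in Sections 3.1, 4 and 5. In an undirected graph, $\delta(X)$ is the set of edges with exactly one end in $X$, and $d(X)=|\delta(X)|$.

**Parallel computation.** All algorithms run on a deterministic CREW PRAM with $m^{O(1)}$ processors. Reachability, and shortest paths with nonnegative $O(\log m)$-bit lengths, take time $O(\log^2m)$ by repeated squaring. Finding a maximal independent set in a graph takes the same time [19]. Using augmenting paths for all pairs at once, we can test $\lambda$-connectivity in time $O(\lambda\log^2m)$.

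The next results are needed only in Section 6.

**Proposition 3.1.** *Each of the following can be computed in NC.*

1. *For fixed $\alpha$, all cuts of a connected undirected multigraph whose size is at most $\alpha$ times the minimum. There are polynomially many [14].*
2. *For an undirected multigraph on $s$ vertices and a polynomially bounded integer $\kappa$, a $\kappa$-certificate: a set of at most $\kappa s$ edges containing at least $\min\{\kappa,d(X)\}$ edges of every cut $\delta(X)$ [14].*
3. *A feasible solution of at least half the optimal value for an explicitly given packing linear program [20].*
4. *For $N$ subsets of a ground set of size at most $N$, a set containing $|S|/2\pm O(\sqrt{|S|\log N})$ elements of each given subset $S$ [21].*

### 3.1 Structural properties of tight sets

Let $K$ be an $\ell$-connected digraph on $V$, where $0\le\ell<\lambda$. For $X\subseteq V$ we define its *far side* $X^*$ and its *value* as follows.

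- For edge connectivity, $X^*=V\setminus X$, and the value is the number of arcs of $K$ entering $X$.
- For vertex connectivity, $X^*$ consists of the vertices outside $X$ that have no arc of $K$ into $X$, and the value is $n-|X|-|X^*|$. Here we assume $n\ge\ell+2$.

In both cases $X\subseteq Y$ implies $Y^*\subseteq X^*$, and $(X\cup Y)^*=X^*\cap Y^*$. If $X$ and $X^*$ are nonempty, the value of $X$ is at least $\ell$. We call such an $X$ *tight* if equality holds. An arc *covers* $X$ if its head is in $X$ and its tail is in $X^*$.

We use three standard consequences of Menger's theorem and these definitions.

- $K$ is $(\ell+1)$-connected if and only if it has no tight set.
- After a set $A$ of arcs is added to $K$, the tight sets are the old tight sets not covered by $A$, with unchanged far sides.
- The map $X\mapsto X^*$ is a bijection from the tight sets of $K$ to those of its reverse. In the reverse, the far side of $X^*$ is $X$.

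**Definition 3.1** (following [23]). A family $\mathcal F$ of tight sets is *$q$-semi-intersecting* if its members have size at most $q$, and any two intersecting members $X,Y$ satisfy:

- $X\cap Y\in\mathcal F$ and $(X\cap Y)^*=X^*\cup Y^*$;
- $X\cup Y\in\mathcal F$, provided that $|X\cup Y|\le q$.

For such $X$ and $Y$, an arc covering $X\cap Y$ or $X\cup Y$ covers $X$ or $Y$. Hence the members not covered by a given arc set again form a $q$-semi-intersecting family. The inclusion-minimal members are called *cores*. A member that meets a core contains it, and so the cores are pairwise disjoint.

A *query* to $\mathcal F$ specifies a vertex $v$ and a set $A$ of arcs on $V$, not necessarily from $G$. It returns the unique minimal member that contains $v$ and is not covered by $A$, or reports that there is none.

**Lemma 3.1.**

1. *For $\rho\in V$, the family $\mathcal F_\rho$ of tight sets $X$ with $\rho\in X^*$ is $n$-semi-intersecting.*
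2. *For vertex connectivity and $q=\lfloor(n-\ell)/2\rfloor$, the family $\mathcal S$ of tight sets of size at most $q$ is $q$-semi-intersecting.*

*A query to either family takes time $O(\lambda\log^2m)$.*

*Proof.* The value is submodular. For vertex connectivity this follows from $(X\cap Y)^*\supseteq X^*\cup Y^*$, and equality in the submodular inequality forces equality in this inclusion.

Let $X,Y$ be intersecting tight sets. If $X^*\cap Y^*\neq\emptyset$, then $X\cap Y$ and $X\cup Y$ both have value at least $\ell$. By submodularity both are tight, and $(X\cap Y)^*=X^*\cup Y^*$. This proves (1).

For (2), it remains to exclude $X^*\cap Y^*=\emptyset$. In that case $X\cup Y$ has value $n-|X\cup Y|\ge n-2q+1\ge\ell+1$. Since $X\cap Y$ has value at least $\ell$, this contradicts submodularity.

To answer a query to $\mathcal F_\rho$, perform at most $\ell+1$ augmentations from $\rho$ to $v$ in $K+A$. For vertex connectivity, split the vertices and give the original arcs infinite capacity. If the maximum flow is $\ell$, the minimum cut closest to $v$ gives the answer, and otherwise there is none. For $\mathcal S$, do this for all $\rho\ne v$ and return the smallest set found, if its size is at most $q$. ∎

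## 4 Covering tight sets

This section is devoted to the following lemma.

**Lemma 4.1.** *Let $\mathcal F$ be $q$-semi-intersecting. Let $L$ be a set of at most $2m$ arcs with costs $c:L\to\{0,\dots,m\}$, such that every member of $\mathcal F$ is covered by at least $p\ge1$ arcs of $L$. With $O(\log n)$ rounds of queries and $O(\log^3m)$ further time, we can find $J\subseteq L$ such that*

- *$c(J)\le c(L)/p$, and*
- *the family of members not covered by $J$ has at most $n/(q+1)$ cores.*

*In particular, if $q=n$ then $J$ covers every member of $\mathcal F$.*

**Setting up notation.** A *run* is a sequence of triples $(X_i,a_i,y_i)$, with $X_i\in\mathcal F$, $a_i\in L$ and $y_i\ge0$, that has two properties.

- **(R1)** $X_i$ is a minimal member among those not covered by $a_1,\dots,a_{i-1}$, and $a_i$ covers $X_i$.
- **(R2)** Each $a\in L$ has nonnegative *residual cost* $c'(a)=c(a)-\sum_{i:\,a\text{ covers }X_i}y_i$, and $c'(a_i)=0$ for all $i$.

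The run is *complete* if its arcs cover every member. By (R1),
$$\text{a member that meets }X_i\text{ and is not covered by }a_1,\dots,a_{i-1}\text{ contains }X_i.\tag{1}$$

### 4.1 Building a run

**Lemma 4.2.** *A complete run can be found within the bounds of Lemma 4.1.*

*Proof.* We extend the empty run in stages. At the start of a stage, let $\mathcal F'$ be the family of members not yet covered, and let $c'$ be the residual costs. One round of queries gives the cores of $\mathcal F'$.

The *halo* of a core $C$ consists of the members of $\mathcal F'$ that contain $C$ and no other core. Members of different halos are disjoint, since their intersection would otherwise contain a core. We will extend the run so that every halo is covered. Each new core then contains at least two old ones, so there are $O(\log n)$ stages.

Fix a core $C$ and a vertex $v\in C$. For $a\in L$, let $M(a)$ be the minimal member of $\mathcal F'$ that contains $C$ and whose far side misses the tail of $a$. Put $M(a)=V$ if there is no such member. This is one query, in which we add the arc $(\operatorname{tail}(a),v)$ to the arcs of the run. For every $Y\in\mathcal F'$ containing $C$,
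$$\operatorname{tail}(a)\notin Y^*\iff M(a)\subseteq Y.\tag{2}$$

Form an auxiliary digraph on $L\cup\{b_0\}$, where $b_0$ is a new node and $M(b_0)=C$. Join $a$ to $b\in L$, with length $c'(b)$, whenever $\operatorname{head}(b)\in M(a)$. Let $\tau$ denote distance from $b_0$. List the reachable nodes as $b_0,b_1,\dots,b_z$ in order of distance, breaking ties first by the least number of steps on a shortest path. Define the chain
$$Y_j=M(b_0)\cup\dots\cup M(b_{j-1}),\qquad 1\le j\le z+1.$$

Every $b_i$ with $i\ge1$ has an earlier in-neighbour, so $\operatorname{head}(b_i)\in Y_i$. If $Y_g$ is the first set of the chain containing this head, then $b_{g-1}$ is the earliest in-neighbour of $b_i$. Therefore
$$\tau(b_i)=\tau(b_{g-1})+c'(b_i).\tag{3}$$
Call $b_j$ *useful* if $Y_{j+1}\ne Y_j$.

**Claim.** *Let $Y\in\mathcal F'$ contain $C$. If $Y\supseteq Y_j$, then none of $b_1,\dots,b_{j-1}$ covers $Y$, and $Y_j\in\mathcal F'$. Conversely, if no useful arc among $b_1,\dots,b_{j-1}$ covers $Y$, then $Y\supseteq Y_j$.*

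The first assertion follows from (2), and from the fact that $Y_j$ is then a union of members containing $C$ and has size at most $q$. For the converse, assume inductively that $Y\supseteq Y_i$ with $i<j$. If $b_i$ is not useful, then $Y_{i+1}=Y_i$. Otherwise $b_i$ has its head in $Y$ but does not cover $Y$, so $M(b_i)\subseteq Y$ by (2). This proves the claim.

Let $t$ be the largest index such that $Y_t$ is in the halo of $C$. Equivalently, it is the largest such that $Y_t\ne V$, $|Y_t|\le q$, and $Y_t$ contains no other core. Then $Y_1,\dots,Y_t$ all lie in the halo.

Some arc of $L$ covers $Y_t$. This arc is reachable and is not among $b_1,\dots,b_{t-1}$, so $t\le z$. By the maximality of $t$, the arc $b_t$ is useful. By (2), each useful $b_j$ with $j\le t$ covers $Y_j$. These useful arcs cover the whole halo: by the claim, an uncovered member of the halo would contain $Y_{t+1}$, which would put $Y_{t+1}$ in the halo.

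Give the index $j\le t$ the weight $\tau(b_j)-\tau(b_{j-1})$. For each useful $b_j$ with $j\le t$, in order, append $(Y_j,b_j,y)$ to the run, where $y$ is the total weight of the indices $h$ with $Y_h=Y_j$.

Every member of $\mathcal F'$ inside $Y_j$ contains $C$, so the claim gives (R1). For (R2), an unreachable arc covers no $Y_j$. A reachable arc $b_i$ can cover $Y_j$ only if $g\le j\le i$, with $g$ as in (3). Its residual cost therefore falls by at most $\tau(b_i)-\tau(b_{g-1})=c'(b_i)$. If $b_i$ is appended, it covers $Y_i$ and hence all of $Y_g,\dots,Y_i$, so its residual cost becomes zero. Arcs from earlier stages cover no member of $\mathcal F'$ and keep residual cost zero.

No arc covers members of two different halos. We may thus treat all cores simultaneously and concatenate their triples in any order of the cores. Residual costs remain integers in $[0,m]$, so a stage takes two rounds of queries and $O(\log^2m)$ further time. ∎

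### 4.2 Pruning a run

**Proof of Lemma 4.1.** Take a complete run. By (1), if $i<j$ and $X_i$ meets $X_j$, then $X_i\subsetneq X_j$. Thus the sets $X_i$ form a laminar family. We call its maximal sets *top sets*. Since an arc of the run covers no later set,
$$a_j\text{ covers }X_i\iff \operatorname{head}(a_j)\in X_i\subseteq X_j.$$
So the sets covered by $a_j$ form a downward path from $X_j$ in the laminar forest.

Select all top sets. Whenever $X_j$ is selected, also select the maximal sets $X_i\subseteq X_j$ that miss the head of $a_j$. This is a reachability computation. Let $J$ consist of the arcs $a_j$ of the selected sets. Their downward paths partition the forest, so *each $X_i$ is covered by exactly one arc of $J$*. By (R2),
$$c(J)=\sum_i y_i\qquad\text{and}\qquad p\sum_i y_i\le c(L),$$
which gives the cost bound.

**Claim.** *Suppose that $|U|\le q$, and that every $X_i$ meeting $U$ is contained in $U$. Then $J$ covers every member contained in $U$.*

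Suppose not, and let $Y\subseteq U$ be a maximal member not covered by $J$. Let $a_h$ be the first arc of the run that covers $Y$. By (1), $X_h\subseteq Y$. Let $a_j\in J$ cover $X_h$. Then $j>h$, $X_h\subsetneq X_j$, and the head of $a_j$ lies in $Y$.

We have $X_j\not\subseteq Y$, as otherwise the earlier arc $a_h$ would cover $X_j$. Hence $Y\cup X_j$ is a larger member inside $U$, and some arc of $J$ covers it. This arc does not cover $Y$, so it covers $X_j$ and must be $a_j$. But the head of $a_j$ is in $Y$ and its tail is in $(Y\cup X_j)^*\subseteq Y^*$. So $a_j$ covers $Y$, a contradiction that proves the claim.

Now let $Y$ be any member not covered by $J$, and let $Y^+$ be the union of $Y$ and all top sets that meet it. Every $X_i$ meeting $Y^+$ is contained in $Y^+$, so the claim forces $|Y^+|\ge q+1$.

If a top set $X_j$ meets $Y$, the claim with $U=X_j$ shows that an arc of $J$ covers $Y\cap X_j$. That arc must cover $X_j$, so it is $a_j$, and the head of $a_j$ lies in $Y$. Consequently no top set meets two disjoint uncovered members. The sets $Y^+$, as $Y$ ranges over the cores of the uncovered family, are therefore pairwise disjoint. There are at most $n/(q+1)$ of them. ∎

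## 5 Directed and undirected graphs

**Setting up notation.** Let $G,I,w,r$ be as in Theorem 1.1. We maintain a set $F\subseteq I$, initially $F=I$, and put $K=G-F$. We pass through levels $j=r,r-1,\dots,1$. At the start of level $j$, the (di)graph $K$ is $\ell$-connected with $\ell=\lambda-j$. We move edges from $F$ to $K$ until no tight set remains.

Let $L$ be the set of arcs arising from the current $F$, each with cost equal to the weight of its edge. Thus $c(L)=\mu\,w(F)$.

**Lemma 5.1.** *Throughout level $j$, every tight set of $K$ is covered by at least $j+\mu$ arcs of $L$.*

*Proof.* Let $X$ be tight, and let $F_0\subseteq F$ have at most $\mu$ edges. By compatibility, $G-F_0$ has $\lambda$ paths from a vertex of $X^*$ to a vertex of $X$, disjoint in the relevant sense.

For edge connectivity, at most $\ell$ of them use an arc of $K$ entering $X$. For vertex connectivity, at most $\ell$ of them meet $V\setminus(X\cup X^*)$. In either case, each of the other paths uses its own edge of $F\setminus F_0$ to go from $X^*$ to $X$. So at least $j\ge1$ covering edges remain after any $\mu$ or fewer are removed, and the lemma follows. ∎

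A *step* applies Lemma 4.1, with $p=j+\mu$, to a family from Lemma 3.1. The family is taken in the current $K$, or in its reverse with $L$ reversed too. The edges underlying the output $J$ are then moved from $F$ to $K$. They weigh at most $\mu\,w(F)/(j+\mu)$, so
$$\text{a step leaves at least a }\tfrac{j}{j+\mu}\text{ fraction of }w(F).\tag{4}$$

**Lemma 5.2.** *Each level can be completed in at most $\gamma/\mu$ steps.*

*Proof.* We treat the two kinds of connectivity separately.

*Edge connectivity.* Fix a vertex $\rho$. A step for $\mathcal F_\rho$ in $K$ removes the tight sets that miss $\rho$. A step for $\mathcal F_\rho$ in the reverse removes those that contain $\rho$. In an undirected graph the complement of a tight set is tight, so the first step suffices.

*Vertex connectivity.* Put $q=\lfloor(n-\ell)/2\rfloor$, and perform a step for $\mathcal S$. Since $n\ge3\lambda>3\ell$, the number of remaining cores is at most
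$$\frac{n}{q+1}<\frac{2n}{n-\ell}\le3.$$
So there are at most two. Choose a vertex $\rho$ in each, and for each chosen vertex perform a step for $\mathcal F_\rho$ in the reverse. This removes all tight sets containing a chosen vertex. After at most three steps, no tight set has $|X|\le q$.

Three symmetric steps remove all tight sets with $|X^*|\le q$. In an undirected graph they are unnecessary. Since a tight set satisfies $|X|+|X^*|=n-\ell$, none remains. ∎

**Proof of Theorem 1.1.** After level 1, $K$ is $\lambda$-connected, so $F$ is a deletion set. For $\mu\in\{1,2\}$ we have $j/(j+\mu)\ge(j/(j+1))^\mu$. By (4) and Lemma 5.2,
$$w(F)\ge w(I)\prod_{j=1}^r\Big(\frac{j}{j+1}\Big)^{\gamma}=\frac{w(I)}{(r+1)^\gamma}.$$
The algorithm uses $O(r\log n)$ rounds of queries and $O(r\log^3m)$ further time. Lemma 3.1 gives the stated bound. ∎

**Proof of Theorem 1.2.** For vertex connectivity with $n<3\lambda$ there are $O(\lambda^2)$ edges, and we test them one at a time. Otherwise, repeat the following round until no edge of $W$ is deletable.

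1. Compute the set $D\subseteq W$ of currently deletable edges, and the graph of conflicts on $D$.
2. Find a maximal independent set $I$ of this graph, and charge each edge of $D\setminus I$ to one of its neighbours in $I$.
3. For $e\in I$, let $w(e)$ be one plus the number of edges charged to $e$.
4. Apply Theorem 1.1 with $r=\lambda$, and delete the resulting set $F$.

The set $I$ is compatible and $w(I)=|D|$. An edge charged to a member of $F$ is undeletable after the round, and an undeletable edge never becomes deletable again. Hence $|D|$ falls by at least $w(F)\ge|D|/(\lambda+1)^\gamma$.

There are $O(\lambda^\gamma\log m)$ rounds, each taking time $O(\lambda^2\log^3m)$. The union of the deleted sets is a deletion set, and it is maximal in $W$ by the stopping rule. ∎

## 6 Extension to unbounded edge connectivity

Throughout this section, $G$ is undirected and $\lambda$-edge-connected. Let $D$ be the set of deletable edges in $W$, and let $\mathrm{opt}$ be the largest size of a deletion set in $D$. Theorem 1.3 will follow from the next lemma.

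**Lemma 6.1.** *If $\lambda\ge8$ and $D\ne\emptyset$, then a deletion set $F\subseteq D$ of size $\Omega(\mathrm{opt}/\log^7m)$ can be found in NC.*

**Setting up notation.** No edge of $D$ lies in a cut of size $\lambda$. Thus two edges of $D$ conflict exactly when they lie in a common cut of size $\lambda+1$.

Partition $V$ into *classes*, putting two vertices together if no cut of size $\lambda$ separates them. Choose a root $\rho_P$ in each class $P$. Each $e\in D$ has both ends in one class $P$. A *witness* for $e$ is a set $X$ with
$$d(X)=\lambda+1,\qquad e\in\delta(X),\qquad \rho_P\notin X.$$
The *rank* of $e$ is the maximum of $|X\cap P|$ over its witnesses, or $0$ if it has none. Let $N(e)$ be the set of edges of $D$ that conflict with $e$ and have rank at least that of $e$.

The next lemma lets us express the conflicts by linear constraints. Such ordered constraints are familiar from elimination graphs [24], and the proof reflects the cyclic structure of crossing minimum cuts [7].

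**Lemma 6.2.** *For every $e\in D$, a deletion set $F$ contains at most four edges of $N(e)$.*

*Proof.* Let $e=uv$ have its ends in the class $P$. Let $f\in N(e)$, and take a witness $Y$ for $e$ with $f\in\delta(Y)$.

First, the ends of $f$ lie in $P$. Otherwise some $T\supseteq P$ with $d(T)=\lambda$ misses both ends of $f$. Each of the four sets into which $Y$ and $T$ divide $V$ is then crossed by $e$ or $f$, and so has degree at least $\lambda+1$. But these four degrees sum to at most $2d(Y)+2d(T)=4\lambda+2$, a contradiction.

The set $Y$ contains exactly one of $u,v$. By symmetry, it suffices to show that $F$ contains at most two edges $f\in N(e)$ for which $u\in Y$.

Let $M$ be the union of all witnesses for $e$ that contain $u$. The union and the intersection of two such witnesses are crossed by $e$, so both have degree at least $\lambda+1$. Submodularity shows that the union is a witness. Hence $M$ is a witness, and $F$ contains at most one edge of $\delta(M)$.

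Since $Y\subseteq M$, any other $f$ under consideration has both ends in $M$. Let $X$ be a witness for $f$ attaining its rank. Then $|X\cap P|\ge|M\cap P|$, while $X$ misses an end of $f$, which lies in $M\cap P$. So $X\setminus M$ meets $P$.

Both $X\setminus M$ and $V\setminus(X\cup M)$ therefore split $P$, and have degree at least $\lambda+1$. They partition $V\setminus M$, so the number of edges between them is at least
$$\tfrac12\big(2(\lambda+1)-d(M)\big)=\tfrac{\lambda+1}{2}.$$
These edges belong to $\delta(X)$. It follows that $f$ crosses a bipartition of $M$, namely $(M\cap X,\,M\setminus X)$, whose two parts are joined by at most $(\lambda+1)/2$ edges.

Suppose that two edges of $F$ cross such bipartitions. If the bipartitions coincide, the degrees of the two parts in $G-F$ sum to at most
$$(\lambda+1)+2\big(\tfrac{\lambda+1}{2}-2\big)<2\lambda.$$
If they differ, their common refinement has at least three parts, with at most $\lambda-1$ edges of $G-F$ running between different parts. The degrees of these parts in $G-F$ sum to at most $(\lambda+1)+2(\lambda-1)<3\lambda$. Either case contradicts the $\lambda$-connectivity of $G-F$. ∎

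The following lemma reduces the number of cuts that matter to a polynomial. The contraction procedure in its proof is that of Benczúr and Karger [3].

**Lemma 6.3.** *Let $\kappa=\lfloor\lambda/8\rfloor\ge1$. Given $D_1\subseteq E(G)$, we can find in NC a set $D_2\subseteq D_1$ such that $|D_2|\ge|D_1|/2$ and $G-D_2$ is $\kappa$-connected.*

*Proof.* Put $H=G-D_1$. Maintain a partition $\mathcal P$ of $V$, initially into singletons, such that no cut of $H$ with fewer than $\kappa$ edges splits a part. Write $H/\mathcal P$ for the contraction with loops removed.

While $H/\mathcal P$ has more than $2\kappa|\mathcal P|$ edges, compute a $\kappa$-certificate of it and contract all edges outside the certificate. This preserves the invariant and at least halves the number of edges, so there are $O(\log m)$ iterations.

If one part remains, take $D_2=D_1$. Suppose that $s\ge2$ parts remain. Then $G/\mathcal P$ has at least $\lambda s/2\ge4\kappa s$ edges, of which at most $2\kappa s$ come from $H$. Hence $|D_1|\ge2\kappa s$. Let $Q$ be a $\kappa$-certificate of $G/\mathcal P$, and take $D_2=D_1\setminus Q$. As $|Q|\le\kappa s$, the size bound holds. A cut that splits a part has at least $\kappa$ edges of $H$, and any other cut has at least $\kappa$ edges of $Q$. ∎

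**Lemma 6.4.** *Given $m^{O(1)}$ sets of edges and a positive integer $i=O(\log m)$, we can find in NC a set $R$ such that every given set $S$ satisfies*
$$\tfrac12\,2^{-i}|S|-\beta\le|R\cap S|\le\tfrac32\,2^{-i}|S|+\beta,$$
*where $\beta=O(\log^2m)$ is a positive integer.*

*Proof.* Apply Proposition 3.1(4) $i$ times, each time to the surviving elements. If $s$ elements of $S$ survive before an application, its error is $O(\sqrt{s\log m})\le s/(10i)+\beta_0$, with $\beta_0=O(i\log m)$. Each application thus multiplies $s$ by a factor in $\frac12(1\pm\frac1{5i})$, up to an additive $\beta_0$. The additive errors form a geometric series with sum at most $3\beta_0$. Finally, $(1\pm\frac1{5i})^i$ lies between $\frac12$ and $\frac32$. ∎

**Proof of Lemma 6.1.** List all cuts of $G$ of size at most $2\lambda$, by Proposition 3.1(1). This list determines $D$, the conflicts, the classes and the ranks. Consider the program that maximizes $x(D)$ over $x\in[0,1]^D$ subject to
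$$x(D\cap\delta(X))\le d(X)-\lambda\quad\text{whenever }\lambda<d(X)\le2\lambda,$$
$$x(N(e))\le4\quad\text{for all }e\in D.$$
By Lemma 6.2, the indicator vector of every deletion set in $D$ is feasible. Proposition 3.1(3) gives a feasible $x$ with $x(D)\ge\mathrm{opt}/2\ge1/2$. For *every* cut,
$$x(D\cap\delta(X))\le2(d(X)-\lambda),\tag{5}$$
since $d(X)\le2(d(X)-\lambda)$ when $d(X)>2\lambda$.

The entries of $x$ below $1/(4m)$ carry at most half of $x(D)$. Group the other entries by powers of two. We obtain a power of two $\theta\in[1/(8m),1]$ and a set $D_1\subseteq D$ such that $x_e\ge\theta$ on $D_1$ and $\theta|D_1|=\Omega(\mathrm{opt}/\log m)$.

Let $D_2$ be given by Lemma 6.3, and let $\mathcal C$ be the family of cuts with fewer than $\lambda$ edges in $G-D_2$. Since $\lambda\le16\lfloor\lambda/8\rfloor$, Proposition 3.1(1) lists $\mathcal C$.

Apply Lemma 6.4 with $2^{-i}=\theta/4$ to the set $D_2$, the sets $D_2\cap\delta(X)$ for $X\in\mathcal C$, and the sets $D_2\cap N(e)$ for $e\in D$. The resulting $R\subseteq D_2$ satisfies
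$$|R|=\Omega(\mathrm{opt}/\log m)-\beta,\qquad |R\cap N(e)|\le\beta+2,$$
and, by (5),
$$|R\cap\delta(X)|\le\tfrac34(d(X)-\lambda)+\beta\qquad\text{for }X\in\mathcal C.$$
Every cut outside $\mathcal C$ has at least $\lambda$ edges outside $D_2$. So $G-R$ is $(\lambda-r)$-connected for $r=\min\{\beta,\lambda\}$.

Of any two conflicting edges $e,f$, we have $f\in N(e)$ or $e\in N(f)$. Hence $R$ contains at most $(\beta+2)|R|$ conflicting pairs, and at least half of its edges have at most $4(\beta+2)$ conflicts in $R$. A maximal independent set $I$ among these edges is compatible and has size $\Omega(|R|/\beta)$.

Run the algorithm of Theorem 1.1 on $I$, with unit weights and this value of $r$. Every graph $K$ that arises contains $G-D_2$, so all its tight sets are sides of cuts in $\mathcal C$. We answer the queries by scanning $\mathcal C$ in parallel, instead of computing flows. As there are $O(r\log n)$ rounds of queries, the time is polylogarithmic.

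The output is a deletion set of size $\Omega(|R|/\beta^3)$. If it is empty, return a single edge of $D$ instead. When $\mathrm{opt}$ exceeds a sufficiently large constant times $\beta\log m$, the size is $\Omega(\mathrm{opt}/(\beta^3\log m))=\Omega(\mathrm{opt}/\log^7m)$. For smaller $\mathrm{opt}$, one edge already meets this bound. ∎

**Proof of Theorem 1.3.** For $\lambda<8$, use Theorem 1.2. Otherwise, repeatedly delete the set $F$ given by Lemma 6.1. The union of $F$ and any deletion set of $G-F$ is a deletion set of $G$, so each round lowers $\mathrm{opt}$ by at least $|F|$. After $O(\log^8m)$ rounds we have $\mathrm{opt}=0$, which means that no remaining edge of $W$ is deletable. ∎

## 7 Conclusion

We have shown that minimal $\lambda$-connected spanning subgraphs can be found in NC for every fixed, and even polylogarithmic, $\lambda$. This holds for edge and vertex connectivity in both graphs and digraphs, and for undirected edge connectivity it holds for all $\lambda$. Our methods leave the following questions unanswered.

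**(a)** Does Theorem 1.3 hold for digraphs, or for vertex connectivity? Its proof needs a polynomial bound on the number of near-minimum cuts, and this fails in those settings.

**(b)** Our processor bounds are large polynomials. For fixed $\lambda$, can polylogarithmic time be achieved with near-linear work?

**(c)** Is there an analogue of Theorem 1.1 for non-uniform connectivity requirements?
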